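\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem*{theorem*}{Theorem}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\G{{\mathbb G}}
\def\x{{\bf x}}
\def\cartier{\mathscr{C}_p}
\def\sH{\mathcal{H}}
\def\Fil{\mathrm{Fil}}
\def\ord{\mathrm{ord}}

\title{Dwork crystals and Serre--Tate theory at every height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

We take up the theory of Beukers and Vlasenko \cite{DC-I,DC-II} at the points where its main hypothesis, the invertibility of the Hasse--Witt matrix, fails.

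The Legendre family $y^2=x(x-1)(x-z)$ shows what one can hope for. Let $F(z)=F(1/2,1/2,1|z)$ and let $F_m(z)$ be its truncation below degree $m$. Dwork's congruence
\[
F(z)/F(z^p)\equiv F_{p^s}(z)/F_{p^{s-1}}(z^p)\pmod{p^s}
\]
continues the left-hand side to the residue discs on which $F_p(z)$ is a unit. The other discs are well understood too. The zeros of $F_p$ modulo $p$ are simple. The excellent Frobenius lift extends some distance into their discs \cite{dwork69}. Each of these discs is the Lubin--Tate space of height two, and the whole family carries the sheaf of ring spectra behind topological modular forms. All these facts follow from the theorem of Serre and Tate: the curve has a $p$-divisible group, and the curve and the group have the same deformations.

In \cite{DC-II} Dwork's congruence is extended to A-hypergeometric families of any dimension. There is in general no abelian variety behind such a family. We show that there is nevertheless a $p$-divisible group, which can be read off from the Cartier operator, and that in the Calabi--Yau case it satisfies the Serre--Tate theorem.

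Let us fix notation. Throughout, $p$ is an odd prime, $k$ is an algebraically closed field of characteristic $p$ and $W=W(k)$. The ring $R$ is the $p$-adic completion of $W[t_1,\ldots,t_d,1/D]$, where $d\ge0$ and the polynomial $D$ is not divisible by $p$. It has the Frobenius lift $\sigma$ with $\sigma(t_j)=t_j^p$, and we write $M^\sigma=R\otimes_{\sigma}M$ for an $R$-module $M$. Put $\partial_j=\partial/\partial t_j$ and $\theta_i=x_i\,\partial/\partial x_i$.

Let $\Delta\subset\R^n$ be an $n$-dimensional lattice polytope whose interior $\Delta^\circ$ contains a lattice point. Let $P_l$ be the module of Laurent polynomials over $R$ supported in $l\Delta^\circ$. For a Laurent polynomial $f\not\equiv0\pmod p$ supported in $\Delta$ we put
\[
L_l=f^{-l}P_l,\qquad \Omega_f=\sum_{l\ge1}(l-1)!\,L_l,\qquad d\Omega_f=\sum_{i=1}^n\theta_i\Omega_f .
\]
Our $\Omega_f$ is the module $\Omega_f(\Delta^\circ)$ of \cite{DC-I}. The rule $\sum a_{\bf u}\x^{\bf u}\mapsto\sum a_{p\bf u}\x^{\bf u}$ extends to the $R$-linear Cartier operator $\cartier:\widehat\Omega_f\to\widehat\Omega_{f^\sigma}$ between $p$-adic completions. It satisfies $\cartier\partial_j=\partial_j\cartier$ and $\cartier\theta_i=p\,\theta_i\cartier$.

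For $m\ge1$ let $\beta_m$ be the matrix, indexed by the lattice points of $\Delta^\circ$, whose $({\bf u},{\bf v})$ entry is the coefficient of $\x^{m{\bf v}-{\bf u}}$ in $f^{m-1}$. Thus $\beta_p$ is the Hasse--Witt matrix. With $\tau^m$ the column vector $(\tau_{\bf v}^m)_{\bf v}$, the series
\begin{equation}\label{log}
\ell(\tau)=\sum_{m\ge1}\frac1m\,\beta_m\tau^m
\end{equation}
is the logarithm of a formal group $\Gamma_f$ over $R$, see \cite{St87,Vl18}. For projective hypersurfaces Stienstra \cite{St87} identified $\Gamma_f$ with the formal group of Artin and Mazur \cite{AM77}. If $\Delta$ is reflexive, so that $f=0$ defines a Calabi--Yau family \cite{Ba94}, then $\Gamma_f$ has dimension one. The congruences of \cite{DC-II} concern the points where its height is one.

Our main result combines Theorems \ref{group}, \ref{serre-tate} and \ref{all-heights}.

\begin{theorem*}
Let $\Delta$ be a reflexive polytope whose lattice points span $\F_p^n$. Let $f$ be the general Laurent polynomial supported in $\Delta$, normalized as in \eqref{family} so that it depends on $d=\#(\Delta\cap\Z^n)-n-1$ parameters. There is an explicit polynomial $H(t)$, non-zero modulo $p$, such that the following holds with $D=H$.
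\begin{enumerate}
\item $\Gamma_f$ is the formal group of a $p$-divisible group $\G_f$ over $R$ of dimension $1$ and height $d+1$.
\item At every point of $k^d$ where $H\ne0$, ordinary or not, $\G_f$ is the universal deformation of its fibre.
\end{enumerate}
Moreover, for every odd $p$ and every $h\ge1$ there are such a polytope and a nondegenerate member of its family at which $H\ne0$ and $\Gamma_f$ has height $h$.
\end{theorem*}

The properties of the Legendre family listed above therefore have counterparts on the locus $H\neq0$. The height strata are smooth, and the non-ordinary residue discs are described by Lubin--Tate theory (Theorem \ref{serre-tate}). The excellent Frobenius lift extends into these discs (Corollary \ref{excellent}). The family carries a sheaf of $E_\infty$-ring spectra with formal group $\Gamma_f$ (Corollary \ref{spectra}), so there are Calabi--Yau cohomology theories of every chromatic height at every odd prime. Finally, every one-dimensional formal group of finite height over a complete Noetherian local $W$-algebra with residue field $k$ comes from a Calabi--Yau Laurent polynomial (Corollary \ref{universal}).

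Serre--Tate theory for \emph{ordinary} Calabi--Yau varieties goes back to Deligne's canonical coordinates \cite{De81}. It was developed by Achinger and Zdanowicz \cite{AZ21} and by Brantner and Taelman \cite{BT24}, and Fu \cite{Fu26} studies its relation to Dwork crystals. For K3 surfaces of finite height, Nygaard and Ogus \cite{NO85} used the enlarged formal Brauer group of \cite{AM77}. The height of that group varies in families, and it does not by itself determine the deformations of a non-ordinary surface.

We should say what is not proved here. We do not treat $p=2$ or the points with $H=0$. Nor do we determine which heights occur on $H\ne0$ for a given polytope, such as that of quintic threefolds.

Sections \ref{sec:poles} and \ref{sec:groups} construct $\G_f$ for arbitrary polytopes, with no smoothness assumption on $f$. Section \ref{sec:families} contains the Serre--Tate theorem and its consequences. In Section \ref{sec:example} we compute the height in a family where it is given by power sums of the coefficients.

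\section{Double poles}\label{sec:poles}

The unit-root crystal of \cite{DC-I} is spanned by rational functions with a simple pole. We shall allow double poles. Put
\[
\Phi(\x)=\frac{f^\sigma(\x^p)-f(\x)^p}{p},
\]
a Laurent polynomial over $R$ supported in $p\Delta$. We identify $L_l^\sigma$ with $(f^\sigma)^{-l}P_l$.

\begin{lemma}\label{poles}
We have $\cartier(\widehat\Omega_f)\subset L_1^\sigma+pL_2^\sigma+p^2\widehat\Omega_{f^\sigma}$. For $g\in P_2$,
\begin{equation}\label{cartier2}
\cartier\Bigl(\frac g{f^2}\Bigr)\equiv\frac{\cartier(gf^{p-2})}{f^\sigma}+p\,\frac{\cartier(gf^{p-2}\Phi)}{(f^\sigma)^2}\pmod{p^2\widehat\Omega_{f^\sigma}}.
\end{equation}
\end{lemma}

\begin{proof}
Let $g\in P_l$ and $c=\lceil l/p\rceil$. As in \cite{DC-I}, we write $g/f^l=gf^{pc-l}(f^\sigma(\x^p)-p\Phi)^{-c}$ and expand. This gives
\[
\cartier\Bigl((l-1)!\frac g{f^l}\Bigr)=\sum_{j\ge0}\frac{p^j}{j!}\cdot\frac{(l-1)!}{(c-1)!}\cdot(c+j-1)!\frac{\cartier(gf^{pc-l}\Phi^j)}{(f^\sigma)^{c+j}} .
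\]
The last numerator lies in $P_{c+j}$. We have $\ord_p((l-1)!/(c-1)!)=c-1$, and $\ord_p(p^j/j!)\ge\min(j,2)$ because $p$ is odd. Both assertions follow.
\end{proof}

From now on we assume:
\begin{itemize}
\item[(J)] \emph{The map $P_1^{n+1}\to P_2$, $(g_0,\ldots,g_n)\mapsto g_0f+\sum_i g_i\,\theta_if$, is injective modulo every maximal ideal of $R$.}
\end{itemize}
This map is then split injective. Put $K=\sum_i\theta_iL_1\subset L_2$. Since $\theta_i(g/f)=(f\theta_ig-g\,\theta_if)/f^2$, the sum $L_1+K$ is direct and is a direct summand of $L_2$. Hence
\[
M=L_2/K
\]
is projective, and $L_1$ maps isomorphically onto a direct summand $\Fil\subset M$. We also need the projective module $N=\Fil+pM$. The rule $a+pb\mapsto(a,b)$ identifies $N/pN$ with $(\Fil\oplus M/\Fil)\otimes\F_p$.

By (J), $f$ is non-zero modulo every maximal ideal. So each inclusion $L_{l-1}\subset L_l$ has a complement $Q_l$, and
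\[
\Omega_f=L_2\oplus\Omega',\qquad\Omega'=\bigoplus_{l\ge3}(l-1)!\,Q_l .
\]
In particular $\Omega_{f^\sigma}=(\Omega_f)^\sigma$. Let $\mathcal P$ be the set of $R$-linear maps $\pi:\Omega_f\to M$ which extend the projection $L_2\to M$. It is non-empty and $p$-adically complete. Each $\pi\in\mathcal P$ gives a map $\pi^\sigma:\widehat\Omega_{f^\sigma}\to M^\sigma$, and $\pi^\sigma\cartier$ takes its values in $N^\sigma$ by Lemma \ref{poles}. For $\omega\in\Omega_f$ we have
\begin{equation}\label{derivative}
\cartier\theta_i\omega=p\,\theta_i\cartier\omega\in pK^\sigma+p^2\theta_i\widehat\Omega_{f^\sigma}.
\end{equation}
Thus $\pi^\sigma\cartier(K)\subset p^2M^\sigma\subset pN^\sigma$, and $\pi^\sigma\cartier$ induces a map $\sH_f:M/pM\to N^\sigma/pN^\sigma$. By \eqref{cartier2} it does not depend on $\pi$ and is given by
\begin{equation}\label{HW2}
\sH_f\Bigl(\frac g{f^2}\Bigr)=\Bigl(\frac{\cartier(gf^{p-2})}{f^\sigma},\ \frac{\cartier(gf^{p-2}\Phi)}{(f^\sigma)^2}\Bigr)\in(\Fil^\sigma\oplus M^\sigma/\Fil^\sigma)\otimes\F_p .
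\end{equation}
Its source and target have the same rank.

\begin{definition}
We call $f$ \emph{admissible} if it satisfies {\rm(J)} and $\sH_f$ is bijective.
\end{definition}

Admissibility depends only on $f$ modulo $p$. Indeed, replacing $f$ by $f+p\psi$ changes $\Phi$ modulo $p$ by $\psi^\sigma(\x^p)$, and this adds $\psi^\sigma/f^\sigma$ times the first component of \eqref{HW2} to the second. So it makes sense to call a Laurent polynomial over $k$ admissible. Using Teichm\"uller lifts, one sees that this property is preserved by the rescalings $f\mapsto\lambda_0f(\lambda_1x_1,\ldots,\lambda_nx_n)$ with $\lambda_i\in k^\times$.

\begin{theorem}\label{quotient}
Let $f$ be admissible. There is a unique $\pi\in\mathcal P$ such that
\[
\pi^\sigma\circ\cartier=V\circ\pi
\]
for some linear map $V:M\to M^\sigma$. The map $V$ is an isomorphism of $M$ onto $N^\sigma$. The kernel of $\pi$ contains $d\Omega_f$ and is stable under $\partial_1,\ldots,\partial_d$.
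\end{theorem}

\begin{proof}
Choose a section $s:M\to L_2$. For $\pi\in\mathcal P$ the map $V_\pi=\pi^\sigma\cartier s:M\to N^\sigma$ reduces to $\sH_f$, so it is an isomorphism. Define $T\pi\in\mathcal P$ by
\[
T\pi=V_\pi^{-1}\pi^\sigma\cartier\quad\text{on }\Omega'.
\]
Suppose that $\pi\equiv\pi'\pmod{p^a}$. As $\pi-\pi'$ vanishes on $L_2$, Lemma \ref{poles} shows that $(\pi-\pi')^\sigma\cartier$ has values in $p^{a+2}M^\sigma\subset p^{a+1}N^\sigma$. Hence $T\pi\equiv T\pi'\pmod{p^{a+1}}$. So $T$ has a unique fixed point $\pi$, and we put $V=V_\pi$. Any map with the property in the theorem is fixed by $T$, which gives uniqueness.

The difference $\varepsilon=\pi^\sigma\cartier-V\pi$ vanishes on $s(M)\oplus\Omega'$, and on $K$ it equals $\pi^\sigma\cartier$. Suppose that $\pi(d\Omega_f)\subset p^aM$, as is the case for $a=0$. Then \eqref{derivative} gives
\[
\pi^\sigma\cartier(d\Omega_f)\subset p^{a+2}M^\sigma\subset p^{a+1}N^\sigma .
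\]
Since $K\subset d\Omega_f$, all values of $\varepsilon$ lie in $p^{a+1}N^\sigma$. Therefore $V\pi(d\Omega_f)\subset p^{a+1}N^\sigma$, which means that $\pi(d\Omega_f)\subset p^{a+1}M$. By induction $\pi(d\Omega_f)=0$ and $\varepsilon=0$.

Let $Z=\ker\pi$. Then $\widehat\Omega_{f^\sigma}=s(M)^\sigma\oplus\widehat{Z^\sigma}$. For $\omega\in Z$, Lemma \ref{poles} allows us to write $\cartier\omega=b+p^2c$ with $b\in L_2^\sigma$ and $c\in\widehat{Z^\sigma}$. From $\pi^\sigma\cartier\omega=0$ we get $b\in K^\sigma$. Hence $\partial_jb\in d\Omega_{f^\sigma}$, and
\[
V\pi(\partial_j\omega)=\pi^\sigma(\partial_j\cartier\omega)=p^2\pi^\sigma(\partial_jc).
\]
Suppose that $\pi(\partial_jZ)\subset p^aM$. For $r\in R$ and $\eta\in Z$ we have $\partial_j(r\eta^\sigma)=\partial_j(r)\eta^\sigma+pt_j^{p-1}r(\partial_j\eta)^\sigma$. It follows that $\pi^\sigma(\partial_jc)\in p^aM^\sigma$, and so $\pi(\partial_j\omega)\in p^{a+1}M$. By induction $\pi(\partial_jZ)=0$.
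\end{proof}

\begin{remark}
A quotient of $\widehat\Omega_f$ spanned by double poles was constructed in \cite{DC-III}, assuming that both the first and the second Hasse--Witt determinants are units. Here $\beta_p$ may be singular. For this it is essential to divide by $K$, because modulo $p^2$ the operator $\cartier$ acts on $\theta_iL_1$ through $p\beta_p$. Admissibility imitates the condition that the Newton and Hodge polygons meet at the end of the segment of slope one, and Theorem \ref{quotient} is an explicit relative of the Hodge--Newton decomposition of Katz \cite{Ka79}. We do not use this interpretation.
\end{remark}

\section{Formal groups}\label{sec:groups}

We use the following form of crystalline Dieudonn\'e theory. Let $M$ be a finitely generated projective $R$-module with an integrable, topologically quasi-nilpotent connection $\nabla$. Let $F:M^\sigma\to M$ and $V:M\to M^\sigma$ be horizontal maps with $FV=p$ and $VF=p$. Let $\Fil\subset M$ be a direct summand such that $\Fil^\sigma$ reduces to the kernel of $F$ modulo $p$. Then there is a $p$-divisible group over $R$ with contravariant Dieudonn\'e module $(M,\nabla,F,V)$ and with module of invariant differentials $\Fil$. Over $R/pR$ this is de Jong's theorem \cite[Main Theorem 1]{dJ95}. The lift to $R$ is provided by Grothendieck--Messing theory \cite[Theorem V.1.6]{Me72}, which applies because $p$ is odd.

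\begin{theorem}\label{group}
Let $f$ be admissible. There is a $p$-divisible group $\G_f$ over $R$ with Dieudonn\'e module $M$ and invariant differentials $\Fil$, whose Verschiebung is induced by $\cartier$. Its dimension is $\operatorname{rank}P_1$ and its height is $\operatorname{rank}P_2-n\operatorname{rank}P_1$.

Suppose in addition that $f$ modulo $p$ has Newton polytope $\Delta$ and that $\det\beta_p\not\equiv0\pmod p$. Then the formal group of $\G_f$ is isomorphic to $\Gamma_f$ over $R$.
\end{theorem}

Note that $\det\beta_p$ is not required to be a unit.

\begin{proof}
By Theorem \ref{quotient} the derivations $\partial_j$ induce an integrable connection on $M=\Omega_f/\ker\pi$, and $V$ is horizontal. As $V(M)=N^\sigma\supset pM^\sigma$, we can put $F=pV^{-1}$. Modulo $p$ we have $\ker V=\operatorname{im}F$ and $\ker F=\operatorname{im}V=\Fil^\sigma$. The operator $\nabla(\partial_j)^p$ vanishes on $M^\sigma/pM^\sigma$, and $M/pM$ is an extension of a submodule of this module by a quotient of it. So $\nabla(\partial_j)^{2p}\equiv0\pmod p$, and the connection is topologically quasi-nilpotent. This gives $\G_f$.

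Choose coordinates on the formal group of $\G_f$ which correspond to the basis $\omega_{\bf u}=\x^{\bf u}/f$ of $\Fil$, and let $\ell_\G$ be its logarithm in these coordinates. Then $\iota=\ell_\G^{-1}\circ\ell$ has coefficients in $R[1/p]$ and its linear term is the identity. We must show that its coefficients lie in $R$.

Let $W'$ be the ring of Witt vectors of an algebraic closure of the fraction field of $R/pR$. Sending each $t_j$ to its Teichm\"uller lift gives a map $R\to W'$ which commutes with $\sigma$ and is injective modulo $p$. Thus $R[1/p]\cap W'=R$, and we may work over $W'$.

Now $\beta_p$ is invertible. By \cite{DC-I} there is a matrix $\Lambda$ with $\cartier\omega_{\bf u}\equiv\sum_{\bf v}\Lambda_{\bf u,v}\,\omega_{\bf v}^\sigma$ modulo elements $\eta$ for which $p^s$ divides $\cartier^s\eta$ for all $s$. It satisfies the Dwork congruences
\begin{equation}\label{dwork}
\beta_m\equiv\Lambda\,\sigma(\beta_{m/p})\pmod{p^{\ord_p(m)}}\qquad\text{for }p\mid m,
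\end{equation}
see \cite[Corollary 4.4]{DC-II} with all $\phi_{\bf v}=0$.

Modulo $p$, the map $V:\Fil\to\Fil^\sigma$ has matrix $\beta_p$. So the multiplicative part of $\G_f$ over $W'$ has the full dimension $e=\operatorname{rank}P_1$, and the connected part is $\mu_{p^\infty}^e$. Its Dieudonn\'e module is a quotient of $M$ on which $V$ is bijective, and $\Fil$ maps isomorphically onto this quotient. The elements $\eta$ above map to zero in it. Hence $V$ acts on it by the matrix $\Lambda$. The logarithmic differentials of the $e$ standard characters of $\mu_{p^\infty}^e$ are fixed by $V$. They are therefore of the form $\sum_{\bf u}c_{\bf u}\omega_{\bf u}$, with row vectors $c$ over $W'$ such that $c\Lambda=\sigma(c)$.

For such a $c$, \eqref{dwork} gives $c\beta_m\equiv\sigma(c\beta_{m/p})\pmod{p^{\ord_p(m)}}$. By the Dieudonn\'e--Dwork lemma, $\exp(c\,\ell(\tau))$ has coefficients in $W'$. This series is the value at $\iota(\tau)$ of the character $\exp(c\,\ell_\G)$. The $e$ characters, minus $1$, are coordinates on the formal group over $W'$. So $\iota$ has coefficients in $W'$.
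\end{proof}

\begin{remark}
The proof uses only $\beta_1=1$ and \eqref{dwork}. So \eqref{log} may be replaced by the series formed with the truncations $\gamma_m$ of \cite[Section 4]{DC-II}. In this sense the truncated A-hypergeometric series of \cite{DC-II} are the coefficients of a logarithm of $\G_f$.
\end{remark}

\section{A-hypergeometric families}\label{sec:families}

Let $\Delta$ be reflexive: it is defined by inequalities $\lambda\le1$, where the $\lambda$ are linear forms with integer coefficients. Put $A=\Delta\cap\Z^n$. Then $P_1=R$, and $P_2$ has the basis $\x^{\bf a}$, ${\bf a}\in A$. Condition (J) says that $f,\theta_1f,\ldots,\theta_nf$ are linearly independent at every point.

We assume that $A$ spans $\F_p^n$. Choose $B\subset A$ such that the vectors $(1,{\bf b})$, ${\bf b}\in B$, form a basis of $\F_p^{n+1}$, and consider
\begin{equation}\label{family}
f(\x)=\sum_{{\bf b}\in B}\x^{\bf b}+\sum_{{\bf a}\in A\setminus B}t_{\bf a}\x^{\bf a}.
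\end{equation}
It has $d=\#A-n-1$ parameters. Every Laurent polynomial over $k$ which is supported in $\Delta$ and satisfies (J) can be rescaled into this form for some $B$. Each of its lifts to an Artinian local $W$-algebra with residue field $k$ is then brought into this form by a unique rescaling congruent to $1$.

The polynomials $f$, $\theta_if$ and $\x^{\bf a}$ with ${\bf a}\notin B$ form a basis of $P_2$. So (J) holds, and $M$ is free with basis
\begin{equation}\label{basis}
\omega=\frac1f,\qquad\partial_{\bf a}\omega=-\frac{\x^{\bf a}}{f^2}\quad({\bf a}\in A\setminus B).
\end{equation}
Let $H(t)\in\Z_p[t]$ be a lift of the determinant of \eqref{HW2} in this basis.

\begin{proposition}\label{generic}
Neither $H$ nor $\beta_p$ is zero modulo $p$.
\end{proposition}

\begin{proof}
By rescaling, it suffices to treat $f=1+\epsilon g$, where $g=\sum_{{\bf a}\ne\bf0}v_{\bf a}\x^{\bf a}$ and $\epsilon,v_{\bf a}$ are variables. Clearly $\beta_p=1+O(\epsilon)$.

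Formula \eqref{HW2} also defines a map $L_2\to L_1^\sigma\oplus L_2^\sigma/L_1^\sigma$ modulo $p$. It is enough to show that this map is generically surjective. Take the numerators $\x^{\bf a}$, ${\bf a}\in A$, as a basis of the source, and the numerators $\x^{\bf b}$, ${\bf b}\ne\bf0$, as a basis of $L_2^\sigma/L_1^\sigma$. In this quotient the numerator $1$ equals $-\epsilon^pg^\sigma$.

The first component is $1+O(\epsilon)$ for ${\bf a}=\bf0$ and $O(\epsilon)$ otherwise. The coefficient of $\epsilon^j$ in $f^{p-2}\Phi$ is supported in $j\Delta$. For $j=p-1$ it equals $-\frac1p\binom{2p-2}{p-1}g^{p-1}$, which is $g^{p-1}$ modulo $p$. Since ${\bf b}$ lies on the boundary of $\Delta$, the $({\bf a},{\bf b})$ entry of the second component is $O(\epsilon^p)$ if ${\bf a}=\bf0$, and is $\epsilon^{p-1}c_{\bf a,b}+O(\epsilon^p)$ if ${\bf a}\neq\bf0$. Here $c_{\bf a,b}$ is the coefficient of $\x^{p\bf b-a}$ in $g^{p-1}$.

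It remains to see that $\det(c_{\bf a,b})_{{\bf a,b}\ne\bf0}$ is non-zero modulo $p$. We use convexity, as in \cite{AS16} and \cite[Section 5]{DC-II}. Give $v_{\bf a}$ the weight $|{\bf a}|^2$. A monomial in $c_{\bf a,b}$ expresses $\bf b$ as the average of $\bf a$ and $p-1$ further points. Its weight is therefore at least $p|{\bf b}|^2-|{\bf a}|^2$, with equality only for ${\bf a}={\bf b}$ and the monomial $v_{\bf a}^{p-1}$. So the part of lowest weight of the determinant is $\prod v_{\bf a}^{p-1}$.
\end{proof}

For the rest of this section $f$ is given by \eqref{family} and $R$ is the $p$-adic completion of $W[t,1/H]$. By Theorem \ref{group} we have a $p$-divisible group $\G_f$ over $R$ of dimension $1$ and height $d+1$, with formal group $\Gamma_f$.

\begin{theorem}\label{serre-tate}
Let $t_0\in k^d$ satisfy $H(t_0)\ne0$, let $R_0$ be the completed local ring of $R$ at $t_0$, and let $h$ be the height of $\Gamma_f$ at $t_0$. Then $h\le d+1$, and $\G_f$ over $R_0$ is the universal deformation of its special fibre. In particular there are coordinates with
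\[
R_0=W[[u_1,\ldots,u_{h-1},q_1,\ldots,q_{d+1-h}]]
\]
such that $\Gamma_f$ is the pull-back of the Lubin--Tate group over $W[[u_1,\ldots,u_{h-1}]]$. For $1\le i\le h$, the locus in $k^d$ where the height is at least $i$ is smooth of codimension $i-1$ at $t_0$.
\end{theorem}

\begin{proof}
The universal deformation ring of a $p$-divisible group over $k$ of dimension $1$ and height $d+1$ is a power series ring over $W$ in $d$ variables \cite[Corollaire 4.8]{Il85}. The same is true of $R_0$. So we only need to show that the classifying map is bijective on tangent spaces.

By Grothendieck--Messing theory, first order deformations correspond to first order deformations of the line $\Fil\otimes k$ in $M\otimes k$. The tangent map sends $\partial_{\bf a}$ to the map $\Fil\otimes k\to(M/\Fil)\otimes k$ induced by $\nabla(\partial_{\bf a})$. It is bijective because \eqref{basis} is a basis.

The special fibre is the product of a formal group of height $h$ and $(\Q_p/\Z_p)^{d+1-h}$. A deformation of it consists of a deformation of the formal group together with $d+1-h$ points of that deformation, which are the extension classes \cite[Proposition 4.5]{Dr74}. This gives the coordinates. In the coordinates of \cite{LT66}, height at least $i$ is defined by $p=u_1=\cdots=u_{i-1}=0$.
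\end{proof}

For $h=1$ the $q_j$ are the usual canonical coordinates, with values in the formal multiplicative group. For $h>1$ they take their values in the Lubin--Tate group.

We turn to cohomology theories. A theorem of Lurie, stated in \cite[Theorem 8.1.4]{BL10} and proved in \cite{Da20}, includes the following. Let $\mathcal X$ be a smooth affine $p$-adic formal scheme over $W$. Let $\G$ be a $p$-divisible group on $\mathcal X$ of dimension $1$ and constant height, which is the universal deformation at every closed point. Then there is a sheaf of $E_\infty$-ring spectra on the small \'etale site of $\mathcal X$ whose value on an affine $\operatorname{Spf}R'$ is even and weakly periodic, has $\pi_0=R'$, and has the formal group of $\G$ over $R'$ as its formal group. Theorems \ref{group} and \ref{serre-tate} verify these hypotheses, and we obtain

\begin{corollary}\label{spectra}
The structure sheaf of $\operatorname{Spf}R$ is $\pi_0$ of an \'etale sheaf of even weakly periodic $E_\infty$-ring spectra whose formal group is $\Gamma_f$.
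\end{corollary}

Cohomology theories attached to the formal groups of K3 surfaces were constructed by Szymik \cite{Sz10} by means of Landweber exactness. The sheaves of arbitrary height in \cite{BL10} come from abelian varieties over unitary Shimura varieties.

The last application concerns Dwork's excellent lifts. Write
\[
V\omega=\lambda\,\omega^\sigma+p\sum_{\bf a}\mu_{\bf a}(\partial_{\bf a}\omega)^\sigma,\qquad\lambda,\mu_{\bf a}\in R .
\]
By \eqref{HW2} we have $\lambda\equiv\beta_p\pmod p$. For another Frobenius lift $\varphi(t_{\bf a})=t_{\bf a}^p+y_{\bf a}$, the class of $1/f^\varphi$ in $M^\sigma$ is
\[
\Theta(y)=\sum_{j\ge0}\pi^\sigma\Bigl(\frac{(-\sum_{\bf a}y_{\bf a}\x^{\bf a})^j}{(f^\sigma)^{j+1}}\Bigr)=\Theta_0(y)\,\omega^\sigma+\sum_{\bf a}\Theta_{\bf a}(y)(\partial_{\bf a}\omega)^\sigma .
\]
Following Dwork, and as in \cite{DC-III}, we call $\varphi$ \emph{excellent} if $V\omega$ is a multiple of this class. The factor is the unit root function belonging to $\varphi$.

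\begin{corollary}\label{excellent}
There is a unique excellent Frobenius lift on the $p$-adic completion of $R[1/\beta_p]$. Both this lift and its unit root function continue analytically to the region
\[
|t_{\bf a}|\le1,\qquad|H(t)|=1,\qquad|\beta_p(t)|>p^{-(p-2)/(p-1)} .
\]
\end{corollary}

\begin{proof}
The lift is excellent precisely when
\begin{equation}\label{fixed}
y_{\bf a}=\frac{p\mu_{\bf a}}{\lambda}\,\Theta_0(y)-\bigl(\Theta_{\bf a}(y)-y_{\bf a}\bigr)\qquad\text{for all }{\bf a}\in A\setminus B.
\end{equation}
The series $\Theta_0-1$ and $\Theta_{\bf a}-y_{\bf a}$ begin in degree $2$, and their terms of degree $j$ have coefficients in $\frac1{j!}R$. Let $\rho<p^{-1/(p-1)}$ be a rational power of $p$ with $\rho\geq 1/p$, and put $\kappa=\rho\,p^{1/(p-1)}<1$. On $|y|\le\rho$ the terms of degree $j$ have Lipschitz constant at most $\rho^{j-1}/|j!|\le\kappa^{j-1}$.

On the affinoid $|\beta_p|\ge1/(p\rho)$ we have $|\lambda|=|\beta_p|$, and hence $|p\mu_{\bf a}/\lambda|\le\rho$. So the right-hand side of \eqref{fixed} is a contraction on the tuples of analytic functions of norm at most $\rho$ on this affinoid. Its fixed points are compatible as $\rho$ increases. For $\rho=1/p$ we get the unique solution with all $y_{\bf a}$ in $p$ times the completion of $R[1/\beta_p]$. The unit root function is $\lambda/\Theta_0(y)$, and $|\Theta_0(y)-1|<1$.
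\end{proof}

\section{Example}\label{sec:example}

It remains to find admissible polynomials of large height. Put $r=p-1$. For $1\le j\le m$ take variables $y_{j,1},\ldots,y_{j,r-1}$ and a constant $z_j\in k^\times$, and abbreviate $y_{j,r}=z_j/(y_{j,1}\cdots y_{j,r-1})$. We consider
\begin{equation}\label{example}
f=\sum_{j=1}^m\,(y_{j,1}+\cdots+y_{j,r}),
\end{equation}
a Laurent polynomial in $n=m(p-2)$ variables. For $p=3$ it is $\sum_j(x_j+z_j/x_j)$.

Its Newton polytope $\Delta$ is spanned by the rays of the fan of $(\mathbb P^{p-2})^m$. So $\Delta$ is reflexive, its lattice points are the vertices and the origin, and the vertices of each facet form a basis of $\Z^n$. Here $d=m$. When $z_1=1$, the polynomial \eqref{example} is a member of the family \eqref{family}, where $B$ consists of the exponents of the $n$ variables and of $y_{1,r}$. The conditions below are homogeneous in the $z_j$, so this normalization is harmless. Write
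\[
s_e=z_1^e+\cdots+z_m^e,\qquad n_i=1+p+\cdots+p^{i-1}.
\]

\begin{proposition}\label{power-sums}
Suppose that $s_1=0$, $s_2\ne0$ and $p\nmid m$. Then $f$ is admissible, and the height of $\Gamma_f$ is the least $i$ with $s_{n_i}\ne0$.
\end{proposition}

\begin{proof}
Replace the $z_j$ by their Teichm\"uller lifts, and represent elements of $L_2$ by their numerators. The module $K$ is spanned by the differences $y_{j,i}-y_{j,r}$. So $M$ has the basis $1,\varepsilon_1,\ldots,\varepsilon_m$, where $\varepsilon_j$ is the common class of the $y_{j,i}$. The line $\Fil$ is spanned by $f=r\sum_j\varepsilon_j$.

The first component of $\sH_f(g)$ is the constant term of $gf^{r-1}$. It is $0$ for $g=1$, and it is $(p-2)!\,z_j\equiv z_j$ for $g=y_{j,1}$. Since
\[
p\,\cartier(gf^{p-2}\Phi)=f^\sigma\cartier(gf^{p-2})-\cartier(gf^{2r}),
\]
the second component is $-\frac1p\cartier(gf^{2r})$, computed in $M^\sigma/\Fil^\sigma$.

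Give all variables degree $1$ in $\Z/r\Z$. Then every $y_{j,i}$ and every $y_{j,i}^p$ has degree $1$. Hence $\cartier(f^{2r})$ is just the constant term of $f^{2r}$, which is
\[
(2r)!\Bigl(\sum_{j<l}z_jz_l+2^{-r}\sum_jz_j^2\Bigr)\equiv-\frac p2\,(s_1^2+s_2)\pmod{p^2}.
\]

For the same reason $\cartier(y_{j,1}f^{2r})$ has no constant term. Expand $y_{j,1}f^{2r}$ as a polynomial of degree $p+r$ in all the $y_{l,i}$. A monomial with exponents $e_{l,i}$ has coefficient $(2r)!\,e_{j,1}/\prod e_{l,i}!$. The monomials that survive under $\cartier$ are
\[
y_{l,i}^p\,(y_{l',1}\cdots y_{l',r})=z_{l'}\,y_{l,i}^p,
\]
and such a monomial is sent to $z_{l'}\varepsilon_l^\sigma$. Put $c=(2r)!/p!$, so that $c\equiv1\pmod p$. There are three kinds of monomials with $e_{j,1}\ne0$:
\begin{itemize}
\item those with $l'=j$ and a given $l\ne j$ contribute $c\,rz_j\,\varepsilon_l^\sigma$;
\item those with $l'=l=j$ contribute $c\,\frac{p+r}{p+1}\,z_j\,\varepsilon_j^\sigma$;
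\item those with $l'\ne j$ and $(l,i)=(j,1)$ contribute $c\,p\,(s_1-z_j)\,\varepsilon_j^\sigma$.
\end{itemize}
We have $\frac{p+r}{p+1}\equiv r+2p\pmod{p^2}$. So the sum is congruent to $cz_jf^\sigma+p(s_1+z_j)\varepsilon_j^\sigma$ modulo $p^2$. Since $s_1=0$ in $k$, we find
\begin{equation}\label{matrix}
\sH_f(1)=\Bigl(0,\ \frac{s_2}2\cdot1\Bigr),\qquad\sH_f(\varepsilon_j)=\bigl(z_j,\ -z_j\varepsilon_j^\sigma\bigr).
\end{equation}
If $\lambda_0\cdot1+\sum_j\lambda_j\varepsilon_j$ lies in the kernel, then $\lambda_0=0$, the $\lambda_jz_j$ are all equal, and their sum is zero. As $p\nmid m$, they vanish. So $f$ is admissible.

Regard $F$ as a $p$-linear operator on $M/pM$. The height $h$ is the dimension of its nilpotent part. The kernel of $F$ is the line spanned by $\xi_1=\sum_j\varepsilon_j$. Therefore a vector in $\ker F^i\setminus\ker F^{i-1}$ lies in the image of $F$ if and only if $i<h$. This image is the kernel of $V$ modulo $p$, that is, the kernel of the first component of $\sH_f$. Moreover, $\sH_f(\xi)=(0,\eta^\sigma)$ means that $V\xi\equiv p\eta^\sigma$ modulo $pV(M)$, and then $F\eta\equiv\xi\pmod p$.

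By \eqref{matrix}, a vector $\sum_j\lambda_j\varepsilon_j$ thus lies in the image of $F$ exactly when $\sum_j\lambda_jz_j=0$, and then it is the image of $-\sum_j(\lambda_jz_j)^{1/p}\varepsilon_j$. Starting from $\xi_1$, we obtain vectors $\xi_i\in\ker F^i\setminus\ker F^{i-1}$ for $i\le h$. By induction their coordinates satisfy $(\lambda_jz_j)^{p^{i-1}}=(-1)^{i-1}z_j^{n_i}$. So for $i\le h$ we have $i<h$ if and only if $s_{n_i}=0$.
\end{proof}

Recall that a Laurent polynomial with Newton polytope $\Delta$ is \emph{nondegenerate} if its restriction to each face of $\Delta$, including $\Delta$ itself, has no singular zero in the torus. For \eqref{example} the condition on proper faces is automatic. The critical points are given by $y_{j,1}=\cdots=y_{j,r}=w_j$ with $w_j^r=z_j$, and the critical value is $r\sum_jw_j$. So $f$ is nondegenerate if and only if none of the sums $\sum_jw_j$ vanishes.

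\begin{theorem}\label{all-heights}
For every odd prime $p$ and every $h\ge1$ there is an admissible, nondegenerate Laurent polynomial $f$ over $\overline\F_p$ with reflexive Newton polytope such that $\Gamma_f$ has height $h$.
\end{theorem}

\begin{proof}
For $h=1$, add a general constant to a general polynomial \eqref{example} and use Proposition \ref{generic}.

Let $h\ge2$ and $q=p^{h+1}$. Form a list $z_1,\ldots,z_m$ in which each $z\in\F_q^\times$ occurs with a multiplicity congruent modulo $p$ to
\[
1+\operatorname{Tr}_{\F_q/\F_p}\bigl(z^{-2}+z^{-n_h}\bigr).
\]
The sum of $z^e$ over $\F_q^\times$ is $-1$ if $q-1$ divides $e$, and $0$ otherwise. Multiplication by $p$ modulo $q-1$ rotates the $h+1$ digits in base $p$. Comparing digits, we find
\[
m\equiv-1\pmod p,\qquad s_2=s_{n_h}=-1,\qquad s_{n_1}=\cdots=s_{n_{h-1}}=0 .
\]
By Proposition \ref{power-sums}, $f$ is admissible of height $h$.

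To achieve nondegeneracy, we first append $p$ copies of each of $p^h$ new elements of $\overline\F_p^\times$. This changes neither the power sums nor $m$ modulo $p$. Choose $w_j$ with $w_j^r=z_j$. At least $p^h$ of them are distinct. The point $w=(w_j)$ lies on the variety
\[
X:\quad\sum_jw_j^{p^i-1}=0\qquad(1\le i<h).
\]
The gradients of these equations are the vectors $-(w_j^{p^i-2})_j$. They are linearly independent, because a non-zero polynomial of degree less than $p^h$ cannot vanish at all the $w_j$. So $X$ is smooth at $w$.

Suppose that the component of $X$ through $w$ lies in a hyperplane $\sum_j\zeta_jw_j=0$ with all $\zeta_j^r=1$. Then $(\zeta_j)$ is a combination of the gradients. So $\zeta_j=Q(w_j)$ for a polynomial $Q$ of degree less than $p^{h-1}$ with $Q(0)=0$. The non-zero polynomial $Q^r-1$ has degree less than $p^h$ and vanishes at all the $w_j$, which is impossible. Hence a general point of this component avoids these finitely many hyperplanes. It still has all $z_j\ne0$, $s_2\ne0$ and $s_{n_h}\ne0$.
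\end{proof}

\begin{corollary}\label{universal}
Let $S$ be a complete Noetherian local $W$-algebra with residue field $k$. Every one-dimensional commutative formal group over $S$ whose reduction has finite height is isomorphic to $\Gamma_f$, for some Laurent polynomial $f$ over $S$ with reflexive Newton polytope and nondegenerate reduction.
\end{corollary}

\begin{proof}
One-dimensional formal groups over $k$ are classified by their height. Choose a point $t_0$ of the required height by Theorem \ref{all-heights}. The given group is obtained from the Lubin--Tate group by a map $W[[u_1,\ldots,u_{h-1}]]\to S$. By Theorem \ref{serre-tate} this map extends to $R_0$, and we take the image of \eqref{family}.
\end{proof}

Heights of Calabi--Yau varieties were studied by van der Geer and Katsura \cite{GK03}. Kawakami, Takamatsu and Yoshikawa \cite{KTY22} compute them for projective hypersurfaces by iterating an operator closely related to the second component of \eqref{HW2}, and they find hypersurfaces of unbounded height over $\F_2$. What we need in addition is admissibility, since this is what allows Theorem \ref{serre-tate} to be applied.

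As a small case of Proposition \ref{power-sums}, take $p=3$ and $b\in\F_9$ with $b^4=-1$. The threefold
\[
x_1+\frac1{x_1}+x_2-\frac1{x_2}+x_3+\frac b{x_3}+x_4-\frac b{x_4}=0
\]
has $s_1=s_4=s_{13}=0$, $s_{40}=1$ and $s_2\ne0$. Its height is therefore $4$. Its four-dimensional residue disc is the total space of the universal formal group over the three-dimensional Lubin--Tate space.

\begin{thebibliography}{xx}
\bibitem{AZ21} P. Achinger, M. Zdanowicz, \emph{Serre--Tate theory for Calabi--Yau varieties}, J. Reine Angew. Math. 780 (2021), 139--196
\bibitem{AS16} A. Adolphson, S. Sperber, \emph{A-hypergeometric series and the Hasse--Witt matrix of a hypersurface}, Finite Fields Appl. 41 (2016), 55--63
\bibitem{AM77} M. Artin, B. Mazur, \emph{Formal groups arising from algebraic varieties}, Ann. Sci. \'Ecole Norm. Sup. 10 (1977), 87--131
\bibitem{Ba94} V. Batyrev, \emph{Dual polyhedra and mirror symmetry for Calabi--Yau hypersurfaces in toric varieties}, J. Algebraic Geom. 3 (1994), 493--535
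\bibitem{BL10} M. Behrens, T. Lawson, \emph{Topological automorphic forms}, Mem. Amer. Math. Soc. 204 (2010), no. 958
\bibitem{DC-I} F. Beukers, M. Vlasenko, \emph{Dwork crystals I}, Int. Math. Res. Notices (2021), 8807--8844
\bibitem{DC-II} F. Beukers, M. Vlasenko, \emph{Dwork crystals II}, Int. Math. Res. Notices (2021), 4427--4444
\bibitem{DC-III} F. Beukers, M. Vlasenko, \emph{Dwork crystals III: from excellent Frobenius lifts towards supercongruences}, Int. Math. Res. Notices (2023), 20433--20483
\bibitem{BT24} L. Brantner, L. Taelman, \emph{Deformations and lifts of Calabi--Yau varieties in characteristic $p$}, preprint (2024)
\bibitem{Da20} J. M. Davies, \emph{On Lurie's theorem and applications}, arXiv:2007.00482
\bibitem{De81} P. Deligne, with L. Illusie, \emph{Cristaux ordinaires et coordonn\'ees canoniques}, in Surfaces alg\'ebriques, Lecture Notes in Math. 868 (Springer, 1981), 80--137
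\bibitem{Dr74} V. Drinfeld, \emph{Elliptic modules}, Math. USSR Sbornik 23 (1974), 561--592
\bibitem{dwork69} B. Dwork, \emph{$p$-adic cycles}, Publ. Math. IH\'ES 37 (1969), 27--115
\bibitem{Fu26} Y. Fu, \emph{$p$-adic rigidity and supercongruences at rank two attractors}, arXiv:2609.36045
\bibitem{GK03} G. van der Geer, T. Katsura, \emph{On the height of Calabi--Yau varieties in positive characteristic}, Doc. Math. 8 (2003), 97--113
\bibitem{Il85} L. Illusie, \emph{D\'eformations de groupes de Barsotti--Tate}, Ast\'erisque 127 (1985), 151--198
\bibitem{dJ95} A. J. de Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES 82 (1995), 5--96
\bibitem{Ka79} N. Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque 63 (1979), 113--163
\bibitem{KTY22} T. Kawakami, T. Takamatsu, S. Yoshikawa, \emph{Fedder type criteria for quasi-$F$-splitting}, arXiv:2204.10076
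\bibitem{LT66} J. Lubin, J. Tate, \emph{Formal moduli for one-parameter formal Lie groups}, Bull. Soc. Math. France 94 (1966), 49--59
\bibitem{Me72} W. Messing, \emph{The crystals associated to Barsotti--Tate groups}, Lecture Notes in Math. 264 (Springer, 1972)
\bibitem{NO85} N. Nygaard, A. Ogus, \emph{Tate's conjecture for K3 surfaces of finite height}, Ann. of Math. 122 (1985), 461--507
\bibitem{St87} J. Stienstra, \emph{Formal group laws arising from algebraic varieties}, Amer. J. Math. 109 (1987), 907--925
\bibitem{Sz10} M. Szymik, \emph{K3 spectra}, Bull. London Math. Soc. 42 (2010), 137--148
\bibitem{Vl18} M. Vlasenko, \emph{Higher Hasse--Witt matrices}, Indag. Math. 29 (2018), 1411--1424
\end{thebibliography}
\end{document}
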